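# Gapless Laughlin States: Failure of Haldane's Gap Conjecture at $\nu=1/3$ in a Periodic Magnetic Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Haldane's pseudo-potential Hamiltonian at filling $1/q$, with $q\ge3$ odd, in the lowest Landau level of a smooth, positive, periodic magnetic field. On a torus its ground states are exactly $q$ Laughlin states, whatever the field. We prove that if the flux is sufficiently concentrated near the sites of a square lattice, the gap above these states is $O(1/L)$ along a sequence of tori of side $L\to\infty$. The gap recently established at $\nu=1/3$ in a uniform field therefore does not extend to all ideal Chern bands. The proof combines a new necessary condition for a gap with a theorem on Laughlin's classical plasma: at every inverse temperature $\beta>4$, the one-component plasma in a sufficiently concentrated periodic background is a dielectric.

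## 1 Introduction

The theory of the fractional quantum Hall effect rests on Laughlin's wave function [15] and on the short-range interactions of Haldane [13] and Trugman and Kivelson [28], of which it is an exact zero-energy state. These Hamiltonians were conjectured to have a spectral gap uniform in the system size; see [26]. Nachtergaele, Warzel and Young [22] proved such a gap for a truncation of the $\nu=1/3$ model on a thin cylinder (see also [30]). For the full $\nu=1/3$ interaction in a uniform field, the conjecture was settled on the sphere in [23]. Better constants and the planar case are treated in [12], a hierarchy of lower bounds in [27], and weak potentials in [24].

Laughlin's construction uses only holomorphy, and so it applies unchanged to the Aharonov–Casher zero modes [2] of a non-uniform field. These are the standard models of *ideal Chern bands*, and their exact Laughlin states are a basic argument for fractional Chern insulators in moiré materials [16, 29]. The question is whether the gap is as robust as the ground states.

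Liu and Zhu [18] showed that the gap survives modulations whose projection onto the Landau level is small. Liang and Yao [17] showed that the energy density above filling $1/3$ stays positive for all bounded periodic modulations. On the other hand, Moitra and Sodemann Villadiego [21] predicted that a lattice of narrow solenoids, each carrying $q$ flux quanta, destroys the gap. Their argument is that Laughlin's plasma then becomes a dielectric. The evidence for this consists of simulations [7, 8] and the first orders of a formal cluster expansion [3, 21]. In this paper we prove both the existence of the dielectric phase and the absence of a gap.

We identify $\mathbb R^2$ with $\mathbb C$. *Cells* are the unit squares centered at the points of $\mathbb Z^2$. A *profile* is a smooth, strictly positive, $\mathbb Z^2$-periodic function $b$ with $b(iz)=b(z)$ and integral one over a cell. It is *$\sigma$-concentrated* if, in the cell at the origin,
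$$b(z)\le\sigma^{-2}\quad\text{for }|z|\le\sigma,\qquad b(z)\le\sigma\quad\text{for }|z|>\sigma. \tag{1.1}$$

For odd $L$, let $\Lambda=\mathbb C/L\mathbb Z^2$ and $N=L^2$. Let $\mathcal L$ be a Hermitian line bundle over $\Lambda$ with a connection $\nabla$ of magnetic field $2\pi qb$, that is, $[\nabla_1,\nabla_2]=-2\pi iqb$. It is determined up to two Aharonov–Bohm phases. We set
$$D=\tfrac12(\nabla_1-i\nabla_2),\qquad \bar D=\tfrac12(\nabla_1+i\nabla_2),\qquad \mathfrak h=\ker\bar D .$$
The lowest Landau level $\mathfrak h$ has dimension $qN$, so $N$ electrons correspond to filling $1/q$.

Fix a measurable unit frame of $\mathcal L$. Let $c_r(x)$ be the fermionic annihilation operator associated with the functional $\varphi\mapsto(D^r\varphi)(x)$ on $\mathfrak h$. The Hamiltonian is
$$H=\sum_{m<q,\ m\text{ odd}}\int_\Lambda Q_m(x)^*Q_m(x)\,dx,\qquad Q_m(x)=\sum_{r=0}^m(-1)^r\binom mr c_r(x)c_{m-r}(x). \tag{1.2}$$
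For $b\equiv1$, the $m$-th term is a multiple of Haldane's $m$-th pseudo-potential. For $q=3$, it is the projected Trugman–Kivelson interaction used in [18]. We write $H_L$ for the restriction of $H$ to $\bigwedge^N\mathfrak h$, and $\operatorname{gap}H_L$ for its smallest nonzero eigenvalue.

### 1.1 Main results

**Theorem 1.1 (Absence of a gap).** *For every odd $q\ge3$ there are $\sigma_0>0$ and an odd integer $\ell>1$ with the following property. If $b$ is $\sigma$-concentrated with $\sigma\le\sigma_0$, there is $C<\infty$ such that*
$$\dim\ker H_L=q,\qquad \operatorname{gap}H_L\le \frac CL$$
*for all sufficiently large $L=\ell^n$ and all Aharonov–Bohm phases.*

The proof is given in Section 2. The field is fixed as $L\to\infty$, and it is bounded above and away from zero. The conclusion is unchanged if the terms of (1.2) are given positive weights bounded above and below. As Section 1.2 shows, the ground states arise from those of the uniform field by multiplication with a positive function that does not depend on the phases. The ground-state degeneracy and the many-body Chern number are thus those of the ordinary Laughlin liquid, and they do not detect the loss of the gap.

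Our second result concerns the classical plasma. Let $G$ be the Green function of $\Lambda$, with $-\Delta G=2\pi(\delta-L^{-2})$. Denote by $\langle\cdot\rangle_L$ the expectation with respect to the probability density
$$p_L(z_1,\dots,z_N)\propto\exp\Big(-\beta\sum_{i<j}G(z_i-z_j)+\beta\sum_i(G*b)(z_i)\Big). \tag{1.3}$$
With $\mathbb T=\mathbb C/\mathbb Z^2$, we introduce the polarization and the charge fluctuations,
$$\xi=\frac1L\sum_jz_j\in\mathbb T,\qquad \rho_L(f)=\sum_jf(z_j/L)-\int_\Lambda b(z)f(z/L)\,dz .$$

**Theorem 1.2 (Dielectric phase).** *For every $\beta>4$ there is an odd integer $\ell>1$, and for every $\chi_0>0$ there is $\sigma_0>0$, with the following property. If $b$ is $\sigma$-concentrated with $\sigma\le\sigma_0$, there is $\chi\in(0,\chi_0]$ such that*
$$\lim_{L=\ell^n\to\infty}\big\langle e^{2\pi i\,m\cdot\xi+i\rho_L(f)}\big\rangle_L=\exp\Big(-2\pi^2\chi|m|^2-\frac{\chi}{2(1+2\pi\beta\chi)}\int_{\mathbb T}\nabla f\cdot\nabla f\Big) \tag{1.4}$$
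*for all $m\in\mathbb Z^2$ and all smooth $f:\mathbb T\to\mathbb C$ with $\|\operatorname{Im}f\|_{C^3}\le1$.*

This is proved in Section 3. The dielectric constant $1+2\pi\beta\chi$ is finite, whereas perfect screening corresponds to $\chi=\infty$. Moreover, $\xi$ converges to a narrow Gaussian rather than to the uniform distribution. This is the criterion for an insulator in [25].

For the two-component Coulomb gas, such a phase was established by Fröhlich and Spencer [11]. At small activity it was extended up to the critical temperature in [9, 10, 19]. The gas (1.3) has no charge-conjugation symmetry, and its sine-Gordon weight is complex, so we give a self-contained renormalization group argument. It follows the method of Brydges and Yau [6, 5] and borrows three further devices:

- the complex translation for charged terms, from [9, 11];
- the reblocking and the recursively defined weights, which adapt those of [1];
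- the tuning of the stiffness in advance, with the test function entering only at the last scale, as in [4].

Several questions are left open. We do not treat the charge gap, fields with one flux quantum per cell, or the expected crystallization at large $q$ in a uniform field. The threshold $\sigma_0$ is not explicit, and we expect the true order of the gap to be $L^{-2}$. The condition $\beta>4$ is believed to be optimal [3].

### 1.2 Reformulation

Let $\beta=2q$, and let $\theta$ be the odd Jacobi theta function of $\mathbb T$. Then $G(z)=-\log|\theta(z/L)|+\pi(\operatorname{Im}z)^2/L^2$ up to a constant. In a suitable gauge, sections of $\mathcal L$ have the form
$$f(z)\exp\big(-\pi q(\operatorname{Im}z)^2+q\,(G*b)(z)\big).$$
Here $\bar D$ acts as $\bar\partial$ on $f$, and $f$ obeys the same quasi-periodicity conditions as for $b\equiv1$.

By Haldane and Rezayi [14], the function $\tilde v(\xi)\prod_{i<j}\theta((z_i-z_j)/L)^q$ obeys these conditions in each variable exactly when $v=\tilde v\,e^{-\pi q(\operatorname{Im}\xi)^2}$ is a section of a certain line bundle $\mathcal M$ over $\mathbb T$. This bundle has the uniform field $2\pi q$, and its phases depend on $\mathcal L$.

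For any smooth section $v$ of $\mathcal M$, let $\Psi_v$ be the resulting antisymmetric $N$-particle wave function. We use $\sum_{i<j}(y_i-y_j)^2=N\sum y_i^2-(\sum y_i)^2$ for $y_i=\operatorname{Im}z_i$. After a normalization independent of $v$, this gives
$$\bar D_j\Psi_v=L^{-1}\Psi_{\bar Dv},\qquad \overline{\Psi_v}\,\Psi_{v'}=(\bar vv')(\xi)\;p_L . \tag{1.5}$$

Up to a constant factor, $Q_m(x)$ applies $(D_1-D_2)^m$ and then sets $z_1=z_2=x$; here subscripts on $D$ and $\bar D$ label particles. An antisymmetric holomorphic function vanishes to odd order on the diagonals. Hence $\ker H_L$ consists of the states vanishing there to order at least $q$.

Divide such a state by $\prod\theta^q$ and expand it, as a function of $z_1$, in a basis of holomorphic sections of $\mathcal M$ evaluated at $\xi$. The coefficients are entire and periodic in $z_2,\dots,z_N$, and hence constant. Thus
$$\ker H_L=\{\Psi_\vartheta:\bar D\vartheta=0\},\qquad\dim\ker H_L=q. \tag{1.6}$$

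## 2 Proof of the absence of a gap

We first state a condition on the plasma that a gap would impose, and deduce Theorem 1.1 from it and Theorem 1.2. The condition is proved in Sections 2.2 and 2.3. In this section, constants depend on $q$ and $b$, but not on $L$ or the phases.

### 2.1 A necessary condition for a gap

Let $\varrho=\sum_je^{2\pi i\operatorname{Re}z_j/L}$. Since $b$ is periodic, $\varrho=\rho_L(e^{2\pi ix_1})$.

**Theorem 2.1 (Gap criterion).** *Let $b$ be any profile and $\gamma=\operatorname{gap}H_L$. Let $\vartheta,v$ be smooth sections of $\mathcal M$ with $\bar D\vartheta=0$ and $\bar Dv=\vartheta$. Then for $2\pi/L\le t\le1$,*
$$\frac1{\pi^2}\big\langle|\varrho|^2|\vartheta(\xi)|^2\big\rangle_L\le\Big(1+\frac{t^2}{\gamma^2}\Big)\Big(\big\langle|v(\xi)|^2\big\rangle_L+\frac C{Lt}\big\langle|\vartheta(\xi)|^2+|v(\xi)|^2\big\rangle_L\Big). \tag{2.1}$$

The two sides are responses to the same perturbation, at wave number $2\pi/L$ and at wave number zero. For a perfectly screening plasma and the best choice of $v$, both are $\langle|\vartheta|^2\rangle_L/(\pi q)$. In a weakly polarizable dielectric they differ by a factor close to two.

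*Proof of Theorem 1.1.* The dimension of the kernel is given by (1.6).

Since $\deg\mathcal M=q\ge3$, the Riemann–Roch theorem lets us prescribe the value and first derivative at $0$ of a holomorphic section. It also shows that $\bar D$ is onto. Choose a holomorphic $\vartheta$ with $|\vartheta(0)|=1$ and a solution of $\bar Dv=\vartheta$. Subtract a holomorphic section from $v$ so that $v(0)=Dv(0)=0$.

All possible bundles $\mathcal M$ are translates of one another. By compactness, $\vartheta$ and $v$ can therefore be chosen with $C^2$-norms bounded in terms of $q$ alone. Writing $|\xi|$ for the distance to $0$ in $\mathbb T$, Taylor's theorem gives
$$|v(\xi)|^2\le|\xi|^2+C_q|\xi|^3,\qquad|\vartheta(\xi)|^2\ge(1-C_q|\xi|)_+ .$$

By Theorem 1.2 with $\beta=2q$, the pair $(\xi,\varrho)$ converges in law to a pair of independent variables. The first is a centered planar Gaussian of variance $\chi$ per component, taken modulo $\mathbb Z^2$. The second has mean square $4\pi^2\chi/(1+4\pi q\chi)$. Using Fatou's lemma for the second bound, we obtain
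$$\limsup\big\langle|v|^2\big\rangle_L\le2\chi+C_q'\chi^{3/2},\qquad\liminf\frac1{\pi^2}\big\langle|\varrho|^2|\vartheta|^2\big\rangle_L\ge\frac{4\chi\,(1-C_q'\sqrt\chi)}{1+4\pi q\chi},$$
uniformly in the phases.

Take $\chi_0$ small, depending only on $q$. For large $L$, (2.1) then yields
$$\tfrac72\chi\le\Big(1+\frac{t^2}{\gamma^2}\Big)\Big(\tfrac52\chi+\frac{C}{Lt}\Big),$$
where we may assume $C\ge\pi\chi$. The choice $t=2C/(\chi L)$ gives $\gamma^2\le6t^2$, which is the claim. ∎

### 2.2 One-particle estimates

We have $\bar D\bar D^*=\bar D^*\bar D+\pi qb\ge\pi q\min b>0$. Hence
$$S=\bar D^*(\bar D\bar D^*)^{-1}$$
is a right inverse of $\bar D$ with range $\mathfrak h^\perp$, and $\Pi=1-S\bar D$ is the orthogonal projection onto $\mathfrak h$.

For $k\in\{0,2\pi/L\}$, let $e_k(z)=e^{ik\operatorname{Re}z}$. Let $d^k_r(x)$ be the annihilation operator associated with the functional $\varphi\mapsto(D^rSe_k\varphi)(x)$ on $\mathfrak h$.

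**Lemma 2.2 (Locality).** *There is $c>0$ such that for $r,r'<q$,*
$$\|c_r(x)\|\le C,\qquad|\{c_r(x),c_{r'}(y)^*\}|\le Ce^{-c\operatorname{dist}(x,y)}, \tag{2.2}$$
$$\|S\|\le C,\qquad\|e_k^{-1}Se_k-S\|\le Ck,\qquad\|d_r^k(x)-e_k(x)d_r^0(x)\|\le Ck. \tag{2.3}$$

*Proof.* The norm of a fermionic annihilation operator is the norm of its functional. Let $\mathcal H^r$ denote the magnetic Sobolev spaces. Since $b$ is smooth and periodic, the elliptic estimates are uniform in $L$ and the phases. Thus $\bar D\bar D^*:\mathcal H^{r+1}\to\mathcal H^{r-1}$ has a uniformly bounded inverse for $r\ge0$, and on $\mathfrak h$ all Sobolev norms are equivalent.

By Cauchy's estimates, $(D^r\varphi)(x)=\langle g_{r,x},\varphi\rangle$ on $\mathfrak h$, where $g_{r,x}$ is supported in the unit disc around $x$ and $\|g_{r,x}\|\le C$. This gives the first bound in (2.2), and shows that the anticommutator equals $\langle g_{r,x},\Pi g_{r',y}\rangle$.

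We now use the Combes–Thomas argument. For real Lipschitz $f$,
$$e^f\,\Pi\, e^{-f}=1-(\bar D^*+\partial f)\big[(\bar D-\bar\partial f)(\bar D^*+\partial f)\big]^{-1}(\bar D-\bar\partial f).$$
If $\|\nabla f\|_\infty$ is small, the bracket is invertible from $\mathcal H^1$ to $\mathcal H^{-1}$ by a Neumann series. The right side is then bounded on $L^2$. Taking $f=c\operatorname{dist}(\cdot,y)$ proves (2.2).

The operator $e_k^{-1}Se_k$ arises from $S$ by replacing $\bar D$ with $\bar D+ik/2$. By the resolvent identity, it differs from $S$ by $O(k)$ on each $\mathcal H^r$. Finally,
$$D^rSe_k\varphi=e_k\,(D+ik/2)^r(e_k^{-1}Se_k)\varphi,$$
so the last bound in (2.3) follows from Sobolev's embedding. ∎

### 2.3 Proof of Theorem 2.1

We normalize $\Psi=\Psi_\vartheta$ to have norm one and set $k=2\pi/L$. Define
$$\Phi_0=L\,\Psi_v,\qquad\Phi_k=\frac L{i\pi}\,\varrho\,\Psi .$$
By (1.5), for both $p\in\{0,k\}$ and all $j$,
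$$\bar D_j\Phi_p=e_p(z_j)\Psi. \tag{2.4}$$
Moreover, $\|\Phi_0\|^2=N\langle|v|^2\rangle_L$, and $\|\Phi_k\|^2/N$ is the left side of (2.1).

Shifting all particles by $1$ preserves $p_L$ and $\xi\in\mathbb T$, and multiplies $\varrho$ by $e^{ik}\ne1$. Therefore $\Phi_k\perp\ker H_L$ by (1.5) and (1.6).

*1. Projection onto the Landau level.* Let
$$T_p=\sum_j(Se_p)_j\Psi,\qquad U_p=\Phi_p-T_p .$$
By (2.4), $U_p\in\bigwedge^N\mathfrak h$. In the $j$-th summand of $T_p$, particle $j$ lies in $\mathfrak h^\perp$ and all others lie in $\mathfrak h$. These summands are thus orthogonal to each other and to $\bigwedge^N\mathfrak h$. Together with (2.3), this gives
$$\|\Phi_p\|^2=\|U_p\|^2+\|T_p\|^2,\qquad\|T_k\|^2\le\|T_0\|^2+CNk,\qquad U_k\perp\ker H_L. \tag{2.5}$$

*2. Pair amplitudes.* Let $\mathcal K$ be the space of square-integrable functions of $(m,x)$ with values in $\bigwedge^{N-2}\mathfrak h$. Define $\mathbf Q:\bigwedge^N\mathfrak h\to\mathcal K$ by $(\mathbf QU)(m,x)=Q_m(x)U$, so that $H_L=\mathbf Q^*\mathbf Q$. Put $w_p=\mathbf QU_p$.

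Both $\Phi_p$ and the summands of $T_p$ with $j\ge3$ vanish to order $q$ at $z_1=z_2$. Only $j=1,2$ contribute to $w_p$, and hence
$$w_p(m,x)=-\sum_r(-1)^r\binom mr\big(d^p_r(x)c_{m-r}(x)+c_r(x)d^p_{m-r}(x)\big)\Psi .$$
Let $e_k$ act on $\mathcal K$ by multiplication in $x$. Since $\Lambda$ has area $N$, Lemma 2.2 implies
$$e_k^{-1}w_k=w_0+w',\qquad\|w'\|\le Ck\sqrt N. \tag{2.6}$$

*3. An intertwining operator.* On $\mathcal K$ define the self-adjoint operator
$$(\mathcal Aw)(m,x)=Hw(m,x)+\sum_{m'}\int_\Lambda[Q_m(x),Q_{m'}(y)^*]\,w(m',y)\,dy .$$
The operators $Q_m(x)$ commute with each other, and so
$$\mathcal A\mathbf Q=\mathbf QH_L. \tag{2.7}$$
This is the normal ordering that is applied to $H^2$ in the lower bounds [12, 23].

The first term of $\mathcal A$ commutes with $e_k$. By (2.2), the kernel of the second term has norm at most $Ce^{-c\operatorname{dist}(x,y)}$. Schur's test therefore gives
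$$\|e_k^{-1}\mathcal Ae_k-\mathcal A\|\le Ck. \tag{2.8}$$

*4. Comparison of resolvents.* Let $\mathcal R=(\mathcal A-it)^{-1}$ and $\mathcal R'=e_k^{-1}\mathcal Re_k$. By (2.7),
$$\operatorname{Re}\langle w_p,\mathcal Rw_p\rangle=\Big\langle U_p,\frac{H_L^2}{H_L^2+t^2}U_p\Big\rangle,\qquad\|\mathcal Rw_0\|^2=\|\mathcal R^*w_0\|^2\le\frac{\|U_0\|^2}{2t}. \tag{2.9}$$
Since $k\le t$, (2.8) and the resolvent identity bound both $\|\mathcal R'w_0\|$ and $\|\mathcal R'^*w_0\|$ by $C\|U_0\|/\sqrt t$. Expanding with (2.6), and using $k\le t\le1$, we find
$$|\langle w_k,\mathcal Rw_k\rangle-\langle w_0,\mathcal Rw_0\rangle|\le C\Big(\frac{k\|U_0\|^2}t+\frac{k\sqrt N\|U_0\|}{\sqrt t}+\frac{k^2N}t\Big)\le\frac{Ck}t\big(N+\|\Phi_0\|^2\big).$$

The first expression in (2.9) is at most $\|U_0\|^2$ for $p=0$. For $p=k$ it is at least $\|U_k\|^2/(1+t^2/\gamma^2)$, because $U_k\perp\ker H_L$. Combining this with (2.5),
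$$\|\Phi_k\|^2\le\Big(1+\frac{t^2}{\gamma^2}\Big)\Big(\|\Phi_0\|^2+\frac{Ck}t\big(N+\|\Phi_0\|^2\big)\Big).$$
Division by $N$ gives (2.1). ∎

## 3 The dielectric phase

We write the plasma as a perturbation of a Gaussian field and integrate that field one scale at a time. Throughout, $\beta>4$ is fixed and $L=\ell^n$ with $\ell\ge101$ odd. Parameters are chosen in the order
$$h,\quad\delta,\quad\ell,\quad A,\quad\varepsilon_0,\quad\sigma_0 .$$
The numbers $h$ and $\delta$ depend only on $\beta$. Unless stated otherwise, so do all constants $C$.

### 3.1 The sine-Gordon representation

Fix a smooth radial probability density $\eta$ supported in $|z|\le1/50$, with $\hat\eta\ge0$. Put $V=\beta(\eta*\log|\cdot|-\log|\cdot|)$. Then $V\ge0$, $V$ vanishes for $|z|\ge1/50$, and $V=-\beta\log|z|+O(1)$ for $|z|\le2$. On $\Lambda$ we have $\beta G=V+\beta\,\eta*G$ up to a constant. Set
$$\omega=e^{V*b},\qquad Z=\int_{|z|\le\sqrt\sigma}\omega,\qquad\lambda=Z^{-1/2}.$$

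For smooth $\varphi:\Lambda\to\mathbb C/2\pi\mathbb Z$, define
$$F(\varphi)=(\lambda Z)^{-N}\sum_{r\ge0}\frac{\lambda^r}{r!}\int_{\Lambda^r}\prod_i\omega(z_i)\prod_{i<j}e^{-V(z_i-z_j)}\;e^{i\sum_j\varphi(z_j)-i\int b\varphi}\,dz. \tag{3.1}$$
Here $\int b\varphi$ is computed cell by cell with any continuous branch of $\varphi$. The choice is irrelevant because each cell has mass one.

For small real $s$, let $\mathbb E_s$ be the expectation over the sum of a uniform constant in $\mathbb R/2\pi\mathbb Z$ and an independent centered Gaussian field with covariance symbol
$$\frac{2\pi\beta\,\hat\eta(p)}{p^2\,(1+2\pi\beta s\,\hat\eta(p))},\qquad p\in\tfrac{2\pi}L\mathbb Z^2\setminus\{0\}. \tag{3.2}$$
Under $\mathbb E_0$, the constant selects $r=N$ in (3.1), and the Gaussian field supplies the interaction $\beta\,\eta*G$. Therefore
$$\big\langle e^{2\pi im\cdot\xi+i\rho_L(f)}\big\rangle_L=\frac{\mathbb E_0F(\varphi+u)}{\mathbb E_0F(\varphi)},\qquad u=\frac{2\pi m\cdot z}L+f_L,\quad f_L=f(\cdot/L).$$
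The linear part of $u$ contributes no background phase, because $b$ is even and $L$ is odd.

Let $\mathcal E_X(\varphi)=\frac12\int_X\nabla\varphi\cdot\nabla\varphi$ and $F_s=e^{s\mathcal E_\Lambda}F$. The density of $\mathbb E_0$ with respect to $\mathbb E_s$ is proportional to $e^{s\mathcal E_\Lambda}$. We insert
$$\mathcal E_\Lambda(\varphi)=\mathcal E_\Lambda(\varphi+u)-\mathcal E_\Lambda(u)+\int\varphi\,\Delta f_L$$
and remove the last term by a Cameron–Martin shift. This gives
$$\big\langle e^{2\pi im\cdot\xi+i\rho_L(f)}\big\rangle_L=\exp\Big(-2\pi^2s|m|^2-\frac s2\int_\Lambda\nabla f_L\cdot\nabla\tilde f_L\Big)\,\frac{\mathbb E_sF_s(\varphi+\tilde u)}{\mathbb E_sF_s(\varphi)}, \tag{3.3}$$
where $\tilde f_L=(1+2\pi\beta s\hat\eta)^{-1}f_L$ and $\tilde u=2\pi m\cdot z/L+\tilde f_L$. The computation is for real $f$, and the identity extends to complex $f$ by analyticity.

We will choose $s$ so that the last ratio in (3.3) tends to one. The following decomposition is constructed in Appendix A. We put $\beta_1=(\beta+4)/2>4$.

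**Lemma 3.1 (Finite-range decomposition).** *For $|s|\le s_0(\ell)$, the field under $\mathbb E_s$ has the law of a uniform constant plus $\zeta_1+\dots+\zeta_n$. The $\zeta_j$ are independent smooth centered Gaussian fields. Their covariances $\mathcal C_j$ are continuous in $s$ and invariant under translations and $z\mapsto iz$. With $\Gamma_j(p)=p^2\hat{\mathcal C}_j(p)$:*

1. *$\sum_j\Gamma_j\le C$, and $\Gamma_{j+1}(p)\le C(1+\ell^{2j}p^2)^{-6}$ for $0\le j\le n-1$.*
2. *For $j\le n-2$, $\mathcal C_{j+1}$ is the periodization of a function that is independent of $n$ and vanishes for $|z|\ge\ell^{j+1}/10$. Moreover,*
$$\mathcal C_{j+1}(0)\ge\beta_1\log\ell-C,\qquad|\nabla^r\mathcal C_{j+1}|\le C\ell^{-jr}\quad(r=1,2,3).$$

We fix $h\ge4$ so that the last constant is smaller than $h/4$.

### 3.2 Polymer activities and norms

A *$j$-block* is a closed square of side $\ell^j$ centered at a point of $\ell^j\mathbb Z^2$. A *$j$-polymer* $X$ is a set of $j$-blocks, identified with their union, and $|X|$ is the number of its blocks. Blocks that meet at a corner count as touching. Distances are taken in the maximum norm, and $X^*$ is the closed $\ell^j/4$-neighborhood of $X$. For a $(j+1)$-polymer $U$, let $\hat U$ be the set of $j$-blocks within distance $16\ell^j$ of $U$. Then $\hat U^*\subset U^*$.

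From now on $\varphi$ denotes a smooth map $\Lambda\to\mathbb R/2\pi\mathbb Z$, and $\psi$ a smooth complex function. We set
$$|\psi|_{j,X}=\max_{0\le r\le3}\ \ell^{jr}\sup_{X^*}|\nabla^r\psi|,$$
and write $[\psi]_{j,X}$ for the same maximum over $1\le r\le3$.

Large fields are controlled by nonnegative quadratic forms in vector fields $g$. Given such a form $\mathfrak a$ at scale $j$, define $\mathfrak a^\sharp$ by
$$\mathbb E\,e^{\frac12\mathfrak a(g+\nabla\zeta_{j+1})}=e^{\frac12\mathfrak a^\sharp(g)}\;\mathbb E\,e^{\frac12\mathfrak a(\nabla\zeta_{j+1})}.$$
With $M_j^X(g)=\sum_{B\subset X}\sum_{r=1}^4\ell^{2jr}\int_{B^*}|\nabla^rg|^2$, let
$$\mathfrak a_0^X=\delta\int_X|g|^2+\delta M_0^X,\qquad\mathfrak a_{j+1}^U=(\mathfrak a_j^{\hat U})^\sharp+\delta M_{j+1}^U. \tag{3.4}$$
The weights are
$$W_j(X,\varphi)=e^{\frac12\mathfrak a_j^X(\nabla\varphi)},\qquad W_j^\sharp(X,\varphi)=e^{\frac12(\mathfrak a_j^X)^\sharp(\nabla\varphi)}.$$

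**Lemma 3.2 (Weights).** *If $\delta$ is small, depending only on $\beta$, the following hold for $j\le n-1$.*

1. *$W_j$ and $W_j^\sharp$ increase with $X$ and depend only on $\nabla\varphi$ in $X^*$. The weight $W_j$ is multiplicative over non-touching polymers, and $\mathfrak a_j^X\ge\delta\int_X|g|^2$.*
2. *$\mathbb E\,W_j(X,\varphi+\zeta_{j+1})\le2^{|X|}W_j^\sharp(X,\varphi)$, and*
$$\mathfrak a_j^X\le(\mathfrak a_j^X)^\sharp\le C\delta\sum_{r=0}^4\ell^{2jr}\int_\Lambda|\nabla^rg|^2 .$$
3. *If $j\le n-2$ and the $j$-block $B$ lies in the $(j+1)$-block $B'$, then*
$$(1+[\varphi]_{j+1,B'})^3\,W_j^\sharp(B,\varphi)\le CW_{j+1}(B',\varphi).$$

This is also proved in Appendix A.

An *activity* at scale $j$ assigns to each connected $j$-polymer $X$ a function $K(X,\varphi+\psi)$ with the following properties:

- It is defined and analytic for $|\psi|_{j,X}<h$, and depends only on the field in $X^*$.
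- It is covariant under translations by $\ell^j\mathbb Z^2$ and under $z\mapsto iz$.
- It satisfies $K(X,-\varphi)=\overline{K(X,\varphi)}$.

We extend $K$ multiplicatively over connected components, with $K(\emptyset)=1$, and put
$$\mathcal Z[K]=\sum_XK(X),\qquad\|K\|_j=\sup_{X\text{ connected}}\ \sup_{\varphi,\ |\psi|_{j,X}<h}A^{|X|}\,\frac{|K(X,\varphi+\psi)|}{W_j(X,\varphi)},$$
where $A\ge1$. For $\mu\in\mathbb R$ we write $K=(\mu,R)$ if $K(B)=\mu\mathcal E_B+R(B)$ on single blocks and $K=R$ on all other connected polymers. By Lemma 3.2(1), $\|K\|_j\le C(A|\mu|+\|R\|_j)$.

### 3.3 The initial activity

**Lemma 3.3 (Initial activity).** *If $A(\sqrt\sigma+|s|)$ is sufficiently small, then $F_s=\mathcal Z[K_0]$ for an activity $K_0=(s,R_0)$ with*
$$\|R_0\|_0\le C(A\sqrt\sigma+A^2s^2).$$

*Proof.* By (1.1), on the cell at the origin
$$C^{-1}(\sigma+|z|)^{-\beta}\le\omega(z)\le C(\sigma+|z|)^{-\beta}.$$
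In particular, $Z$ is comparable to $\sigma^{2-\beta}$.

Call a cell *good* if it contains exactly one particle and this particle lies within $\sqrt\sigma$ of the center. That particle does not interact through $V$ with any other. Sorting (3.1) by the set $Y$ of bad cells gives
$$F=\sum_YF_{\rm bad}(Y)\prod_{B\not\subset Y}g_B,\qquad g_B(\varphi)=\frac1Z\int_{|z-x_B|\le\sqrt\sigma}\omega(z)\,e^{i\varphi(z)-i\int_Bb\varphi}\,dz .$$
Here $x_B$ is the center of $B$, and $F_{\rm bad}$ factorizes over connected components. For $|\psi|_{0,B}<h$, (1.1) yields
$$|g_B(\varphi+\psi)-1|\le C\sqrt\sigma\,(1+[\varphi]_{0,B}).$$

To bound $F_{\rm bad}$, we drop the repulsion between different cells. A cell with $r$ particles then has a phase factor of modulus at most $e^{h(r+1)}$. There are three cases.

- An empty cell has weight at most $C/(\lambda Z)$.
- A cell with one distant particle has weight at most $CZ^{-1}\sigma^{(2-\beta)/2}$.
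- For $r\ge2$, take the center as origin and let $z_1$ be the particle nearest to it. For $i>1$ we have $\omega(z_i)e^{-V(z_i-z_1)}\le C|z_i|^{-\beta}|z_i-z_1|^\beta\le C$. The total weight is thus at most $\sum_{r\ge2}C^r\lambda^{r-1}/(r-1)!\le C\lambda$.

All three are $O(\sigma^{(\beta-2)/2})$. Hence $|F_{\rm bad}(Y,\varphi+\psi)|\le(C\sqrt\sigma)^{|Y|}$.

Expanding the product over good cells gives $F_s=\mathcal Z[K_0]$ with
$$K_0(X)=\sum_{Y\subset X}F_{\rm bad}(Y)\,e^{s\mathcal E_Y}\prod_{B\subset X\setminus Y}\big(e^{s\mathcal E_B}g_B-1\big).$$
We have $|\mathcal E_B(\varphi+\psi)|\le\int_B|\nabla\varphi|^2+h^2$, and $[\varphi]_{0,B}^2\le C\mathfrak a_0^B(\nabla\varphi)$ by the Sobolev and Poincaré inequalities. For $|s|\le\delta/8$ it follows that
$$|K_0(X)|\le\big(C(\sqrt\sigma+|s|)\big)^{|X|}W_0(X),\qquad|K_0(B)-s\mathcal E_B|\le C(\sqrt\sigma+s^2)W_0(B).$$
This proves the bound. The symmetries are inherited from (3.1). ∎

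### 3.4 One renormalization step

**Proposition 3.4 (Contraction).** *There is $C_0\ge1$, depending only on $\beta$, such that for every $\kappa>0$ one can choose $\ell$ and then $A$ with the following property. Let $j\le n-2$, and let $K=(\mu,R)$ be an activity at scale $j$ with $\varepsilon:=A|\mu|+\|R\|_j\le1/A$. Then there is an activity $K_+=(\mu_+,R_+)$ at scale $j+1$ such that*
$$\mathbb E\,\mathcal Z[K](\,\cdot+\zeta_{j+1})=\mathrm{const}\cdot\mathcal Z[K_+]$$
*with a positive constant, and*
$$A|\mu_+-\mu|\le C_0\|R\|_j,\qquad\|R_+\|_{j+1}\le\kappa\varepsilon. \tag{3.5}$$

*Proof.* Write $\zeta=\zeta_{j+1}$ and $\mathcal C=\mathcal C_{j+1}$. In steps 1, 2 and 5, $B$ is a $j$-block in a $(j+1)$-block $B'$, and the field is $\phi=\varphi+\psi$ with $|\psi|_{j+1,B'}<h$. In particular $[\psi]_{j,B}\le h/\ell$. We abbreviate $W^\sharp=W_j^\sharp(B,\varphi)$ and $\varkappa=2\|R\|_j/A$.

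*1. Charged terms.* Expand $R(B)=\sum_{d\in\mathbb Z}R^{(d)}$ in a Fourier series with respect to constant shifts, so that $R^{(d)}(\phi+c)=e^{idc}R^{(d)}(\phi)$. Each $R^{(d)}$ obeys the same bound as $R(B)$. The formula
$$R^{(d)}(\varphi+\psi')=e^{id\psi'(x_B)}R^{(d)}\big(\varphi+\psi'-\psi'(x_B)\big)$$
extends $R^{(d)}$ analytically to all $\psi'$ with $[\psi']_{j,B}\le h/2$.

For real $\tau$, the Cameron–Martin formula reads
$$\mathbb E\,R^{(d)}(\phi+\zeta)=e^{-\tau^2\mathcal C(0)/2}\,\mathbb E\Big[e^{-\tau\zeta(x_B)}R^{(d)}\big(\phi+\zeta+\tau\,\mathcal C(\cdot-x_B)\big)\Big].$$
By our choice of $h$, it extends to $|\operatorname{Im}\tau|\le1$. Taking $\tau=i\operatorname{sgn}d$ and using Lemmas 3.1 and 3.2(2), we obtain for large $\ell$
$$\sum_{d\ne0}|\mathbb E\,R^{(d)}(\phi+\zeta)|\le\varkappa W^\sharp\sum_{d\ne0}e^{|d|h-(|d|-\frac12)\mathcal C(0)}\le C\varkappa\,\ell^{-\beta_1/2}\,W^\sharp. \tag{3.6}$$

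*2. The neutral term.* The function $\mathcal N(\phi)=\mathbb E\,R^{(0)}(\phi+\zeta)$ is invariant under constant shifts. It satisfies $|\mathcal N(\varphi+\psi')|\le\varkappa W^\sharp$ whenever $[\psi']_{j,B}\le h/2$.

Lift $\varphi$ to a real function on $B^*$, and put $y=h+[\varphi]_{j+1,B'}$. Then $[\phi]_{j,B}\le y/\ell$. We apply Cauchy's estimate to $\tau\mapsto\mathcal N(\tau\phi)$ on discs of radius $h\ell/(4y)$ around the points of $[0,1]$. Since $W_j^\sharp(B,\tau\varphi)\le W^\sharp$ for $\tau\in[0,1]$, this gives
$$\big|\mathcal N(\phi)-\mathcal N(0)-\mathcal N'(0)\phi-\tfrac12\mathcal N''(0)(\phi,\phi)\big|\le C\varkappa\,(y/\ell)^3\,W^\sharp .$$
Likewise, $\mathcal N'(0)$ and $\mathcal N''(0)$ have norm at most $C\varkappa$ with respect to $[\cdot]_{j,B}$.

Write $\phi=\phi(x_B)+\phi_1+\phi_2+\phi_3$, where $\phi_1,\phi_2$ are the linear and quadratic Taylor terms at $x_B$. Then $[\phi_r]_{j,B}\le Cy\ell^{-r}$. Invariance under the rotation by $\pi/2$ about $x_B$ forces
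$$\mathcal N'(0)\phi_1=0,\qquad\mathcal N'(0)\phi_2=\alpha\,\ell^{2j}\Delta\phi(x_B),\qquad\mathcal N''(0)(\phi_1,\phi_1)=\nu\,\ell^{2j}(\nabla\phi\cdot\nabla\phi)(x_B),$$
with $|\alpha|,|\nu|\le C\varkappa$. Because $\mathcal N(-\varphi)=\overline{\mathcal N(\varphi)}$, the numbers $\mathcal N(0)$ and $\nu$ are real, and $\alpha$ is purely imaginary.

The remaining terms of first and second order are $O(\varkappa y^2\ell^{-3})$. So are the errors made in replacing the values at $x_B$ by averages over $B$. Hence
$$\Big|\mathcal N(\phi)-\mathcal N(0)-\alpha\int_B\Delta\phi-\nu\,\mathcal E_B(\phi)\Big|\le C\varkappa\,\ell^{-3}y^3\,W^\sharp. \tag{3.7}$$
We set $\mu_+=\mu+\nu$, which gives the first bound in (3.5).

*3. Definition of $K_+$.* For each $j$-block let
$$P_B(\phi)=\mathcal N(0)+\mu\,\mathbb E\,\mathcal E_B(\zeta)+\alpha\int_B\Delta\phi,\qquad I_B=e^{P_B}.$$
Since $\int_\Lambda\Delta\phi=0$, the product of all $I_B$ is a positive constant. This disposes of the marginal term $\Delta\phi$, which charge symmetry would have excluded.

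In the term $K(Y)$ of $\mathcal Z[K]$, insert $1=I_B+(1-I_B)$ for every block outside $Y$. The result is
$$\mathbb E\,\mathcal Z[K](\phi+\zeta)=\Big(\prod_BI_B\Big)\sum_X\tilde K(X),$$
where
$$\tilde K(X)=\prod_{B\subset X}I_B^{-1}\ \sum_{Y\subset X}\mathbb E\,K(Y,\phi+\zeta)\prod_{B\subset X\setminus Y}(1-I_B).$$

We assign to $X$ a random $(j+1)$-polymer $X'$ as follows.

- If $X$ is connected and $|X|<16$, pick one of its blocks uniformly, and let $X'$ be the $(j+1)$-block containing it.
- If $X$ is connected and $|X|\ge16$, let $X'$ be the smallest $(j+1)$-polymer containing $X$.
- In general, take the union over the components of $X$, with independent choices.

Define
$$K_+(U)=\sum_X\operatorname{Prob}(X'=U)\,\tilde K(X),$$
so that $\sum_UK_+(U)=\sum_X\tilde K(X)$.

If $X'=U$, then $X\subset\hat U$. For non-touching $U_1,U_2$, the sets $U_1^*$ and $U_2^*$ are at distance at least $\ell^{j+1}/2$, so the restrictions of $\zeta$ to them are independent. Hence $K_+$ factorizes over connected components. The construction also preserves locality and the symmetries, and so $K_+$ is an activity.

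*4. Polymers with at least two blocks.* A connected $X$ with $|X|\ge2$ satisfies $|X'|\le|X|/2$. This is clear for $|X|<16$. Otherwise, traverse $X$ by a walk through at most $2|X|$ blocks, and cut the walk into pieces of at most $\ell$ blocks. Each piece meets at most four $(j+1)$-blocks, so $|X'|\le4+8|X|/\ell\le|X|/2$.

Now let $X$ have $r$ components, of which $r_1$ are single blocks, and let $X'=U$. Then
$$|U|\le\tfrac12(|X|+r_1)\le|X| .$$
For $|\psi|_{j+1,U}<h$ we have $|\operatorname{Re}P_B|\le C\varepsilon/A$, since $\alpha$ is imaginary. Consequently $|I_B^{-1}|\le C$ and
$$|1-I_B|\le\frac{C\varepsilon}A\Big(1+\Big|\int_B\Delta\varphi\Big|\Big)\le\frac{C\varepsilon}A\exp\Big(\frac\delta2\,\ell^{2j}\int_B|\nabla^2\varphi|^2\Big).$$
Summed over $B\subset\hat U$, the exponents are at most $\frac\delta2M_{j+1}^U(\nabla\varphi)$.

Each component of $X$ contains a component of $Y$ or a block of $X\setminus Y$, and so it supplies a factor $\varepsilon$. Lemma 3.2 and (3.4) therefore give $|\tilde K(X)|\le\varepsilon^r(C/A)^{|X|}W_{j+1}(U)$. It follows that
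$$A^{|U|}|\tilde K(X)|\le\varepsilon^rA^{r_1/2}\,(CA^{-1/2})^{|X|}\,W_{j+1}(U).$$

If $|X|\ge2$, then either $r=1$ and $r_1=0$, or $r\ge2$. In both cases $\varepsilon^rA^{r_1/2}\le\varepsilon$, because $\varepsilon\le1/A$. There are at most $2^{4\ell^2|U|}$ polymers $X\subset\hat U$. For large $A$, the polymers with $|X|\ge2$ thus contribute at most $C2^{4\ell^2}A^{-1/2}\varepsilon$ to $\|R_+\|_{j+1}$.

*5. Single blocks.* With $E_B=\mathbb E\,K(B,\phi+\zeta)$,
$$\tilde K(B)=(E_B-P_B)+(e^{-P_B}-1)E_B+(e^{-P_B}-1+P_B).$$
The last two terms are bounded by $C(\varepsilon/A)^2y^2W^\sharp$. Since $\mathbb E\,\mathcal E_B(\phi+\zeta)=\mathcal E_B(\phi)+\mathbb E\,\mathcal E_B(\zeta)$, the first term equals $\mu_+\mathcal E_B(\phi)$ up to the errors (3.6) and (3.7).

We sum over the $\ell^2$ blocks of $B'$, use $\sum_B\mathcal E_B=\mathcal E_{B'}$, and apply Lemma 3.2(3). Together with step 4, this gives
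$$\|R_+\|_{j+1}\le C\varepsilon\Big(\ell^{2-\beta_1/2}+\ell^{-1}+\ell^2A^{-2}+2^{4\ell^2}A^{-1/2}\Big).$$
Because $\beta_1>4$, the right side is at most $\kappa\varepsilon$ if first $\ell$ and then $A$ are chosen large. ∎

### 3.5 Proof of Theorem 1.2

*1. Choice of $s$.* Apply Proposition 3.4 with $\kappa=1/(16C_0)$; this fixes $\ell$ and $A$. Let $\varepsilon_j=2^{-j}\varepsilon_0$, where $\varepsilon_0\le1/(2A)$ and $\varepsilon_0/A\le\min\{s_0,\chi_0\}$. Starting from Lemma 3.3, the proposition generates activities $K_j=(\mu_j,R_j)$ as long as
$$A|\mu_j|\le\varepsilon_j,\qquad\|R_j\|_j\le\frac{\varepsilon_j}{4C_0}. \tag{3.8}$$
If $\varepsilon_0$ and then $\sigma_0$ are small, Lemma 3.3 gives (3.8) for $j=0$ and all $s$ in $J_0=[-\varepsilon_0/A,\varepsilon_0/A]$. By (3.5), the validity of (3.8) at scale $j$ implies its second inequality at scale $j+1$, as well as
$$A|\mu_{j+1}-\mu_j|\le\varepsilon_j/4 .$$

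For $j\le n-2$, the number $\mu_{j+1}$ is computed from fields in a single set $B^*$. By Lemma 3.1(2), it does not depend on $n$. It is also continuous in $s$. Indeed, the $\zeta_j$ can be realized so that they depend continuously on $s$, and the $s$-independent bound in Lemma 3.2(2) makes all integrands uniformly integrable.

Suppose that (3.8) holds up to scale $j$ on a compact interval $J_j$, and that $A\mu_j$ takes both values $\pm\varepsilon_j$ there. Then the range of $A\mu_{j+1}$ on $J_j$ contains $[-\frac34\varepsilon_j,\frac34\varepsilon_j]$. Hence there is a compact interval $J_{j+1}\subset J_j$ on which this range is exactly $[-\varepsilon_{j+1},\varepsilon_{j+1}]$. We choose $s\in\bigcap_jJ_j$ and set $\chi=s$.

*2. The last scale.* Integrating $\zeta_1,\dots,\zeta_{n-1}$ gives
$$\mathbb E_sF_s(\varphi+\tilde u)=c_L\;\mathbb E\,\mathcal Z[K_{n-1}](c+\zeta_n+\tilde u),$$
where $c$ is the uniform constant and $c_L>0$ does not depend on $\tilde u$.

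The function $\tilde f_L(L\,\cdot)$ converges to $f/(1+2\pi\beta s)$ with all derivatives. For large $L$, the imaginary part of $\tilde u$ therefore lies in the domain of analyticity at every scale. By Lemma 3.2(2), the weights $W^\sharp_{n-1}(X,\operatorname{Re}\tilde u)$ are bounded uniformly in $L$.

There are only $2^{\ell^2}$ polymers at scale $n-1$, and $\|K_{n-1}\|_{n-1}\le C\varepsilon_{n-1}$. Thus the last expectation is $1+O(2^{-n})$, with a constant depending on $\ell$, $m$ and $f$. The ratio in (3.3) tends to one, and (1.4) follows.

*3. Positivity of $\chi$.* We use Mermin's inequality [20]. In this step constants may also depend on $b$ and $f$. Let $f$ be real and nonconstant, and put
$$\mathcal D=\sum_j\nabla f_L(z_j)\cdot\nabla_j,\qquad\mathcal S=-\mathcal D\log p_L-\sum_j\Delta f_L(z_j).$$
Integration by parts gives $\langle\mathcal DO\rangle_L=\langle O\mathcal S\rangle_L$ for Lipschitz $O$. By the Cauchy–Schwarz inequality,
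$$\langle\mathcal D\rho_L(f)\rangle_L^2\le\langle\rho_L(f)^2\rangle_L\,\langle\mathcal D\mathcal S\rangle_L .$$

Since $|\nabla^rG(z)|\le C|z|^{-r}$ for $r=1,2$, each pair term of $\mathcal D\mathcal S$ is $O(L^{-4})$. Each one-body term is $O(L^{-2})$. Hence $\mathcal D\mathcal S$ is bounded uniformly in $L$. Each cell contains one particle on average, so $\langle\mathcal D\rho_L(f)\rangle_L\to\int|\nabla f|^2>0$. It follows that $\liminf\langle\rho_L(f)^2\rangle_L>0$.

Finally, (1.4) for small imaginary multiples of $f$ bounds an exponential moment of $\rho_L(f)$. The second moment therefore converges to $\chi(1+2\pi\beta\chi)^{-1}\int|\nabla f|^2$, and so $\chi>0$. ∎

## A Estimates for the covariances and weights

*Proof of Lemma 3.1.* Put
$$\beta'=\frac{\beta}{1+2\pi\beta s},\qquad t=\frac{2\pi\beta s}{1+2\pi\beta s}.$$
Choose $s_0$ so small that $|t|\le\ell^{-12}$ and $\beta'(1-2|t|)\ge\beta_1$. The symbol (3.2) equals $2\pi\beta'\hat\eta\,m_\infty/p^2$, where $m_\infty=(1-t(1-\hat\eta))^{-1}$. Define
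$$m_j=\sum_{i=0}^jt^i(1-\hat\eta)^i-2|t|^{j+1},\qquad\Theta_j(p)=1-\prod_{i=1}^j\hat\eta(\ell^ip).$$
Both sequences are nondecreasing in $j$, with $1-2|t|\le m_j\le m_\infty$ and $0=\Theta_0\le\Theta_j\le1$. Set
$$\Gamma_{j+1}=2\pi\beta'\hat\eta\,(\Theta_{j+1}m_{j+1}-\Theta_jm_j)\quad(j\le n-2),\qquad\Gamma_n=2\pi\beta'\hat\eta\,(m_\infty-\Theta_{n-1}m_{n-1}).$$
These are nonnegative, and $\sum_j\Gamma_j/p^2$ equals (3.2). We omit the zero mode of $\zeta_n$. The zero modes of the other $\zeta_j$ are absorbed by the uniform constant.

We have
$$\Gamma_{j+1}\le C\hat\eta\,(m_\infty-\Theta_jm_j)\le C\hat\eta(\ell^jp)+C\ell^{-12j}\hat\eta(p).$$
This gives part 1 and, after integration against $|p|^{r-2}$, the derivative bounds.

For $j\le n-2$, $\Gamma_{j+1}$ is the Fourier transform of a radial function of integral zero. Its support has radius at most
$$\tfrac1{50}\Big(j+2+\sum_{i=1}^{j+1}\ell^i\Big)\le\frac{\ell^{j+1}}{10}.$$
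By Newton's theorem, $\mathcal C_{j+1}$ vanishes outside the same disc. Finally,
$$\mathcal C_{j+1}(0)\ge\beta_1\int_{\ell^{-j-1}}^{\ell^{-j}}\big(1-\hat\eta(\ell^{j+1}p)\big)\prod_{i=0}^j\hat\eta(\ell^ip)\,\frac{dp}p\ge\beta_1\log\ell-C,$$
because the function multiplying $dp/p$ is at least $1-C\ell^{2j}p^2-C(\ell^{j+1}p)^{-1}$. ∎

*Proof of Lemma 3.2.* 1. Completing the square gives
$$\mathfrak a^\sharp(g)=\sup_{g'}\big(\mathfrak a(g+g')-\|g'\|^2\big),$$
where $\|\cdot\|$ is the Cameron–Martin norm of $\nabla\zeta_{j+1}$. Thus $\mathfrak a^\sharp\ge\mathfrak a$, and $\mathfrak a^\sharp$ increases with $\mathfrak a$ and with the covariance. It depends on $g$ only where $\mathfrak a$ does. By independence, $\sharp$ is additive on forms supported farther apart than the range of $\mathcal C_{j+1}$. Part 1 now follows by induction from (3.4).

2\. Let $n_j(p)=\sum_{r=1}^4(\ell^j|p|)^{2r}$. As Fourier multipliers, $M_j^X\le4n_j$, and the covariance of $\nabla\zeta_{j+1}$ is at most $\Gamma_{j+1}$. Hence $\mathfrak a_j^X\le a_j$ and $(\mathfrak a_j^X)^\sharp\le a_j/(1-a_j\Gamma_{j+1})$, where
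$$a_0=\delta(1+4n_0),\qquad a_{j+1}=\frac{a_j}{1-a_j\Gamma_{j+1}}+4\delta n_{j+1}.$$

By Lemma 3.1(1) and a geometric sum, $\sum_j(1+n_j)\Gamma_{j+1}\le C$ uniformly in $p$ and $\ell$. Choose $\delta$ so that $16\delta$ times this sum is at most $1/4$. We claim that $a_j\le16\delta(1+n_j)$. Indeed, if this holds below scale $j$, then
$$a_j\le\delta\Big(1+4\sum_{i\le j}n_i\Big)\prod_{i<j}(1-a_i\Gamma_{i+1})^{-1}\le2\delta(1+8n_j).$$
This proves the bound on the forms, and shows that $a_j\Gamma_{j+1}\le1/4$.

For $0\le T\le1/2$ we have $\det(1-T)^{-1/2}\le e^{\operatorname{tr}T}$. Therefore
$$\mathbb E\,e^{\frac12\mathfrak a_j^X(\nabla\zeta_{j+1})}\le\exp\big(\mathbb E\,\mathfrak a_j^X(\nabla\zeta_{j+1})\big).$$
On the right we may multiply $\nabla\zeta_{j+1}$ by a cutoff that is smooth on scale $\ell^j$, equals one on $X^*$, and is supported within distance $\ell^j$ of $X$. Lemma 3.1(1) gives $\mathbb E|\nabla^{r+1}\zeta_{j+1}|^2\le C\ell^{-2j(r+1)}$ for $r\le4$. The exponent is thus at most $C\delta|X|$, which is at most $|X|\log2$ for small $\delta$.

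3\. Let $Y$ consist of the $j$-blocks of $B'$ at distance at least $\ell^{j+1}/5$ from $B$. It covers at least half of $B'$, and $Y^*$ is farther from $B^*$ than the range of $\mathcal C_{j+1}$. By monotonicity and additivity,
$$\mathfrak a_{j+1}^{B'}\ge(\mathfrak a_j^B)^\sharp+\delta\int_Y|g|^2+\delta M_{j+1}^{B'}.$$
The Poincaré and Sobolev inequalities on the square $B'^*$ give
$$[\varphi]_{j+1,B'}^2\le C\Big(\int_Y|\nabla\varphi|^2+M_{j+1}^{B'}(\nabla\varphi)\Big),$$
with a constant that is independent of the scale. Part 3 follows. ∎
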